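# Exact Nash Equilibria on Trees Are Hard with Two Actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Approximate Nash equilibria of tree-structured games with few actions can be computed in polynomial time. Whether an exact equilibrium of a two-action graphical game on a bounded-degree tree can be computed in polynomial time is a question that dates to the introduction of graphical games in 2001. We show that this problem is UEOPL-hard on trees of maximum degree three. It therefore has no polynomial-time algorithm under standard cryptographic assumptions. We also show that polymatrix games are PPAD-complete on trees with three actions and on paths with four actions. The previous bounds were twenty and four hundred actions.

## 1. Introduction

In a *graphical game*, the players are the vertices of a graph, and each player's payoff depends only on its own action and those of its neighbours. The game is *polymatrix* if each payoff is a sum of two-player payoffs, one for each incident edge. Payoffs are rational numbers written in binary.

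### Previous results

Kearns, Littman and Singh [KLS01] introduced graphical games. For two-action games on bounded-degree trees they gave a fully polynomial approximation scheme and an exponential-time exact algorithm. A polynomial-time exact algorithm was claimed in [LKS01].

Elkind, Goldberg and Goldberg [EGG06] showed that the claimed algorithm is incorrect. For two actions they proved:

- a polynomial-time algorithm on graphs of maximum degree two;
- an exponential lower bound on trees for a restricted class of two-pass algorithms;
- PPAD-hardness on graphs of bounded pathwidth that contain cycles.

The case of two actions on trees remained open.

For tree polymatrix games with a constant number of actions, Ortiz and Irfan [OI16] gave an FPTAS, following Barman, Ligett and Piliouras [BLP15]. The best hardness results for acyclic graphs are due to Deligkas, Fearnley and Savani [DFS20]. They proved that exact equilibrium in polymatrix games is PPAD-complete on trees with 20 actions and on paths with 400 actions, and they asked where the boundary of tractability lies.

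### New results

**Theorem 1.** Finding an exact Nash equilibrium of a two-action graphical game on a tree of maximum degree three is UEOPL-hard.

The class UEOPL (Unique End of Potential Line) contains the P-matrix linear complementarity problem, simple stochastic games and parity games [FGMS20]. It is hard on average if both learning with errors and iterated squaring are hard [BCH+22]. Under these assumptions, the polynomial-time algorithm sought in [KLS01, LKS01, EGG06] does not exist. Two actions is the minimum possible, and degree three is optimal by [EGG06].

**Theorem 2.** Finding an exact Nash equilibrium of a polymatrix game is PPAD-complete

1. on trees of maximum degree three with at most three actions per player, and
2. on paths with at most four actions per player.

In both cases, no algorithm finds an $\varepsilon$-equilibrium in time polynomial in the input size and $\log(1/\varepsilon)$, unless PPAD has polynomial-time algorithms.

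Thus the dependence on $1/\varepsilon$ in the Ortiz–Irfan FPTAS cannot be made polylogarithmic, even for three actions.

| Actions | Paths | Trees of maximum degree three |
|---|---|---|
| 2 | polynomial time [EGG06] | **UEOPL-hard** (graphical) |
| 3 | open | **PPAD-complete** (polymatrix) |
| 4 or more | **PPAD-complete** (polymatrix) | **PPAD-complete** (polymatrix) |

Theorem 1 uses non-additive payoffs, so two-action *polymatrix* trees remain open. We also do not determine whether the problem in Theorem 1 is PPAD-hard.

### The idea behind Theorem 1

A subtree defines a relation between two real numbers: the mixed strategy of its top player and that of the player above it. We view this relation as a curve in the plane. We join two subtrees so that an equilibrium is a crossing of their curves.

One curve runs along height 0 and the other along height 5. The nodes of an exponentially long line are assigned alternately to the two curves. At each of its nodes, a curve has a small hole, from which a wide loop emerges. The loop passes through the other curve's holes at the preceding and following nodes. Crossings then occur only where the line ends or fails to be unique.

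The difficulty is to draw these curves with a small tree. There are exponentially many possible loops, they overlap, and an edge carries only one real number in each direction. Section 4 starts from thin disjoint spikes and merges their possible locations in a binary tournament. It then magnifies all the spikes at once.

The computational problem of crossing curves is due to Adler, Daskalakis and Demaine [ADD16]. It is studied in connection with UEOPL in [CC26], and we claim no priority for encoding a line by two curves. Our task is to realise such curves by best responses on a tree. The planar view of best responses comes from [KLS01, EGG06].

Theorem 2 uses the sampling technique familiar from [DGP09, DFS20], Bennett's compute–uncompute method [Ben73], and a two-register encoding in the spirit of Minsky's counter machines.

## 2. Gadgets

A *gadget* is an expression $R$ that relates a real input $x$ to a real output $y$. We write $R(x)$ for the set of possible outputs. There are three rules. In them, $A$ and $B$ are rational polynomials in two variables that are affine in each variable separately.

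- **(G1)** The step $H$, with $H(x)=\{0\}$ for $x<0$, $H(0)=[0,1]$, and $H(x)=\{1\}$ for $x>0$.
- **(G2)** $y=B(y_1,y_2)$, where $y_1\in R_1(x)$ and $y_2\in R_2(x)$.
- **(G3)** $y\in R_1(A(x,u))$, where $u\in R_2(y)$.

Constants, sums, products and affine changes of input are special cases. A *run* assigns an input and an output to every occurrence of a subexpression, consistently with the rules.

Define a bound $\beta(R)$ on the absolute value of the outputs as follows. Put $\beta(H)=1$. In (G2), put $\beta=1+\max|B|$ over the box $|y_i|\le\beta(R_i)$. In (G3), put $\beta=1+\beta(R_1)$. The bit length of $\beta(R)$ is polynomial in the size of $R$.

**Lemma 3.** Given a gadget $R$ and rationals $x_-<x_+$, one can construct in polynomial time a two-action graphical game on a tree of maximum degree three with the following property. Every equilibrium gives, after affine rescaling, a run of $R$ with input $x\in[x_-,x_+]$ and output $y$ such that
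$$x>x_-\ \Rightarrow\ y\ge0,\qquad x<x_+\ \Rightarrow\ y\le0 .$$

*Proof.* Give each player an interval $[l,r]$. Its *value* is $l+(r-l)\pi$, where $\pi$ is the probability of its second action. The first action pays 0. The second pays the player's *gain*, a function that is affine in each neighbour's value separately. By independence, the expected gain equals the gain at the neighbours' values. In equilibrium, positive gain forces the value $r$ and negative gain forces the value $l$.

Each subexpression has an output player $y$, adjacent to the player $x$ who holds its input. For $H$, the player $y$ is a leaf with interval $[0,1]$ and gain $x$. Otherwise $y$ has interval $[-\beta,\beta]$ and an auxiliary child $x'$.

- In (G2), $x'$ holds the input of both $R_1$ and $R_2$. Put $a=x$ and $b=B(y_1,y_2)$.
- In (G3), $x'$ holds the input of $R_1$, and $y$ holds the input of $R_2$. Put $a=A(x,u)$, and let $b$ be the output of $R_1$.

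The gain of $y$ is $x'-a$, and the gain of $x'$ is $b-y$. By the definition of $\beta$, the number $b$ is always interior to the interval of $y$. Working down from the root, choose the interval of $x'$ so that $a$ is always interior to it. All these numbers have polynomial length, and all degrees are at most three.

Suppose $x'>a$ in equilibrium. Then $y$ is at its maximum, so $x'$ has negative gain and is at its minimum. That minimum is less than $a$, a contradiction. Similarly $x'<a$ is impossible. So $x'=a$, which is interior. The gain of $x'$ therefore vanishes, and $y=b$.

Finally, the root has interval $[x_-,x_+]$, holds the input of $R$, and has the output of $R$ as its gain. ∎

Since equilibria always exist, it suffices to restrict the possible runs of our gadgets.

For $0<\kappa<1$, define the *relay* $Z_\kappa$ by $y\in H(x+2u-1)$ and $u\in H(y-\kappa)$. Its outputs lie in $[0,1]$. Since $y<\kappa$ forces $u=0$ and $y>\kappa$ forces $u=1$,
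$$
\begin{aligned}
x<1&\ \Rightarrow\ y=0\text{ or }y\ge\kappa, &\qquad x<-1&\ \Rightarrow\ y=0,\\
x>-1&\ \Rightarrow\ y=1\text{ or }y\le\kappa, & x>1&\ \Rightarrow\ y=1.
\end{aligned}\tag{1}
$$

The next lemma lets one copy of a gadget serve two input ranges.

**Lemma 4.** Let $I_0,I_1$ be bounded open intervals with $\sup I_0<\inf I_1$, and let $f_0,f_1$ be increasing affine maps. From one copy of $R$ and $O(1)$ further operations one can build $R'$ with $\beta(R')=O(\beta(R))$ and
$$R'(x)\subseteq R(f_b(x))\qquad\text{for }x\in I_b,\ b\in\{0,1\}.$$

*Proof.* We give two constructions, each applicable to any gadget $R$. Put $M=\beta(R)$.

*Changing a slope.* For $k>0$, take
$$\bar y\in(R+3MH)\big(x(1+(k-1)u)\big),\qquad u\in H(\bar y-3M/2),$$
and output $\bar y-3MH(x)$. The inner input has the sign of $x$. If $x<0$, then $\bar y\le M$ and $u=0$, so the output lies in $R(x)$. If $x>0$, then $\bar y\ge2M$ and $u=1$, so the output lies in $R(kx)$.

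Using this twice, together with affine changes of input, we can precompose a gadget with any increasing piecewise linear bijection that has two breakpoints. The result is correct away from the breakpoints.

*Identifying two intervals.* Put $\widetilde R(x)=R(x)+4M(H(x-1)-H(-x))$, and take
$$y\in\widetilde R(x-4z),\qquad z\in Z_{1/2}\big(y/(2M)\big).$$

Let $x\in(0,1)$. Then $x-4z<1$, so $y\le M$. By (1), either $z=0$ or $z\ge1/2$. The latter gives $x-4z<0$ and $y\le-3M$, which forces $z=0$. Hence $z=0$ and $y\in R(x)$.

Let $x\in(4,5)$. Then $x-4z>0$, so $y\ge-M$. Either $z=1$ or $z\le1/2$. The latter gives $y\ge3M$, which forces $z=1$. Hence $z=1$ and $y\in R(x-4)$.

To finish, rescale the input of $R$ so that $f_b(I_b)\subseteq(0,1)$, and apply the second construction. Then precompose with the increasing bijection that equals $f_0$ up to $\sup I_0$, equals $f_1+4$ from $\inf I_1$ onwards, and is affine in between. ∎

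Polynomially many nested uses of Lemma 4 give a gadget of polynomial size.

**Lemma 5.** A continuous piecewise linear function can be approximated within $\delta$ on a bounded interval by all outputs of a gadget. The gadget's size is polynomial in the size of the data and $\log(1/\delta)$.

*Proof.* Assume $\delta<1/4$. We first approximate the identity on $(0,1)$. Let $E_0=1/2$. Obtain $E_k'$ from $E_k$ by Lemma 4, with
$$I_0=\big(0,\tfrac{1-\delta}2\big),\qquad I_1=\big(\tfrac{1+\delta}2,1\big),\qquad f_b(x)=2x-b.$$
Put
$$E_{k+1}(x)=\tfrac12+\tfrac12\Big(H(\tfrac12-\delta-x)+H(x-\tfrac12-\delta)\Big)\Big(E_k'(x)-1+H(x-\tfrac12)\Big).$$

Suppose $E_k$ has error at most $e_k$. If $|x-\frac12|>\delta$, the new error is at most $e_k/2$. If $|x-\frac12|<\delta$, the output is $1/2$. At $|x-\frac12|=\delta$, the output is a convex combination of these two kinds of value. So $e_{k+1}\le\max(e_k/2,\delta)$, and $O(\log(1/\delta))$ steps suffice.

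Rescaling gives an approximate identity $E$ on any bounded interval. Then $H(x-a)(E(x)-a)$ approximates $\max(x-a,0)$. Every continuous piecewise linear function is an affine function plus a linear combination of such terms. ∎

**Lemma 6.** Let $Q\subseteq h\mathbb Z$ be a finite set. Suppose membership is given by a Boolean formula in the binary digits of $x/h$, shifted to be nonnegative. There is a polynomial-size gadget whose outputs always lie in $[0,2]$, equal 0 when $\operatorname{dist}(x,Q)>0.6h$, and are at least 1 when $\operatorname{dist}(x,Q)<0.6h$.

*Proof.* Say that a gadget *represents* a set of $m$-bit integers if:

- its outputs always lie in $[0,1]$;
- they equal 1 on the intervals $(k+0.2,k+0.8)$ with $k$ in the set;
- they equal 0 outside the closures of those intervals.

We first represent the set of all $m$-bit integers, and each set defined by one literal, by induction on $m$. For $m=0$, use $H(x-0.2)H(0.8-x)$. When a new leading bit is added, a literal in that bit is represented by a translate of the gadget for all $m$-bit integers.

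Every other case needs two adjacent copies of an existing pattern. Apply Lemma 4 with $I_b=b2^m+(0.1,\,2^m-0.1)$ and $f_b(x)=x-b2^m$, and multiply by
$$\sum_{b=0}^1H(x-b2^m-0.15)\,H\big((b+1)2^m-0.15-x\big).$$
This factor lies in $[0,1]$, vanishes outside $I_0\cup I_1$, and equals 1 on every interval $[k+0.2,k+0.8]$ in range.

For a general formula, push the negations to the literals. Replace AND by $st$ and OR by $s+t-st$. Both are monotone on $[0,1]^2$, so the result represents the set that the formula defines.

Finally, treat the even and odd multiples of $h$ separately. Rescale each gadget so that its intervals have half-width $0.6h$ and are centred on the corresponding points of $Q$. Add the two gadgets. ∎

## 3. Placing a line on the real axis

The complete problem for UEOPL is the following [FGMS20]. We are given circuits $S,P$ from bit strings to bit strings, and a circuit $V$ with nonnegative integer values. They satisfy $P(0)=0\ne S(0)$ and $V(0)=0$. A solution is one of:

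1. $v$ with $P(S(v))\ne v$;
2. $v$ with $S(v)\ne v$, $P(S(v))=v$ and $V(S(v))\le V(v)$;
3. $v\ne0$ with $S(P(v))\ne v$;
4. $v\ne w$ with $S(v)\ne v$, $S(w)\ne w$, and either $V(v)=V(w)$ or $V(v)<V(w)<V(S(v))$.

Call $v$ *good* if $S(v)\ne v$ and neither $v$ nor $P(v)$ is a solution of type 1–3. We may assume that 0 is good. A good $v$ satisfies $P(S(v))=v$ and $V(S(v))>V(v)$. If $v\ne0$, it also satisfies $S(P(v))=v$ and $V(P(v))<V(v)$.

Fix a circuit that, on input $v$, computes $S(v)$, $P(v)$, $V(v)$, $V(S(v))$, $V(P(v))$, and whether $v$ is good. For a bit $b$, let $\langle v,b\rangle$ be the concatenation
$$V(v),\quad v,\quad\text{all gate values of this circuit in topological order},\quad b.$$

Let $n\ge2$ be the length of this string. A *slot* is any $n$-bit string, and slots are ordered lexicographically. The *owner* of a slot is its last bit. A slot is *active* if it equals $\langle v,b\rangle$ for a good $v$. The least active slot is $o=\langle0,0\rangle$.

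An active slot $i$ has *neighbours* $i^-<i<i^+$ of the opposite owner:
$$\langle v,0\rangle^-=\langle P(v),1\rangle,\qquad \langle v,0\rangle^+=\langle v,1\rangle,$$
$$\langle v,1\rangle^-=\langle v,0\rangle,\qquad \langle v,1\rangle^+=\langle S(v),0\rangle .$$
The one exception is that $o$ has no left neighbour.

Let $\sigma_j(i)$ be $-1$ or $+1$ according as the $j$th least significant bit of $i$ is 0 or 1. Put
$$d_j=16^j,\qquad c_i=\sum_{j=1}^n\sigma_j(i)\,d_j.$$
The *positions* $c_i$ increase with $i$ and are at least 32 apart. For active $i$, put $p_i=c_{i^-}$ and $q_i=c_{i^+}$, with the convention $p_o=c_o-32$.

**Lemma 7.** A solution of the UEOPL instance can be computed from either of the following:

- (a) an active slot with an inactive neighbour;
- (b) distinct active slots $i,k$ of the same owner with $p_i<c_k<q_i$.

*Proof.* In case (a) we have a good $v$ and a string $w\in\{S(v),P(v)\}$ that is not good. If $S(w)\ne w$, then $w$ or $P(w)$ is a solution. If $S(w)=w$, then $w=S(v)$. In that case $P(S(w))=v\ne w$, so $w$ is a solution.

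In case (b) we may assume that the neighbours of $i$ are active. Also $i\ne o$, since $o$ is the least active slot and $o^+$ is the very next slot. Write $i=\langle v,b\rangle$ and $k=\langle w,b\rangle$. Put $u=v$ if $b=1$, and $u=P(v)$ if $b=0$. The ordering shows that $u,S(u),w$ are distinct good strings with $V(u)\le V(w)\le V(S(u))$. Two of them form a solution of type 4. ∎

**Lemma 8.** Polynomial-size Boolean formulas can decide whether $i$ is active and, for active $i$, compare a given binary number with $p_i$ and with $q_i$.

*Proof.* Activity is a conjunction of local checks on the recorded gate values. Addition and comparison have polynomial-size formulas, by carry look-ahead.

Fix the owner of $i$. To compare a number with $q_i$, add $\sum_jd_j$ to both, and call the results $t$ and $q$. Each binary digit of $q$ is a constant, a bit of $i$, or a gate applied to more significant digits of $q$.

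Define $\hat t$ by the same rules, but let the gates read the digits of $t$. Then $\hat t$ agrees with $q$ up to and including the first place where $t$ differs from $q$. If $t=q$, then $\hat t=t$. Comparing $t$ with $\hat t$ therefore gives the right answer, and each digit of $\hat t$ has a constant-size formula.

The same argument applies to $p_i$, with $i=o$ treated separately. ∎

## 4. Drawing the loops

Put $D=16^{n+1}$ and $\epsilon=1/D$.

**Proposition 9.** For each $b\in\{0,1\}$ one can construct in polynomial time a gadget $L_b$ such that every run with input $|x|\le D$ and output $y$ has one of two forms.

**Background.** We have $|x-c_k|>30\epsilon$ for every active slot $k$ of owner $b$. Moreover, either $|y|\le1/2$, or $y\le-40$ and $x$ is not the position of any slot.

**Loop.** The run identifies an active slot $i$ of owner $b$ such that:

- $p_i<x<q_i$ and $0\le y\le12$;
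- if $y<6$, then $|x-c_i|>30\epsilon$;
- if $2\le y<6$, then $x$ is within $2\epsilon$ of $p_i$ or $q_i$.

*Proof.* Fix $b$. In this proof, "active" includes having owner $b$.

**Step 1: thin spikes.** For active $i$, let
$$J_i=\{c_i+\epsilon(t-c_i):\ p_i+\epsilon\le t\le q_i-\epsilon\}.$$
This interval contains $[c_i-31\epsilon,c_i+31\epsilon]$. For every $t\in[p_i,q_i]$ we have $|\epsilon(t-c_i)|\le1/4$, because $|t-c_i|\le2D/15+32\le D/4$.

Let $h=\epsilon^2/8$, and let $Q$ consist of the multiples of $h$ in $\bigcup_iJ_i$. It includes the endpoints of every $J_i$. Membership in $Q$ has a polynomial-size formula: round $x$ to the nearest integer $c$, read $i$ from the digits of $c+\sum_jd_j$, check that $c=c_i$, compute $t=c+D(x-c)$, and apply Lemma 8.

Let $R_0$ be six times the gadget of Lemma 6. Every run with input $x_0$ and output $y_0$ is of one of two kinds.

- **(i)** $y_0=0$, and $x_0$ lies in no $J_i$.
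- **(ii)** $0\le y_0\le12$, and $x_0=c_i+\epsilon(t-c_i)$ for an active $i$ and some $t\in[p_i+\epsilon/2,\,q_i-\epsilon/2]$. If $y_0<6$, then $t\le p_i+\epsilon$ or $t\ge q_i-\epsilon$.

In case (ii), rounding $x_0$ identifies $i$.

**Step 2: the merging stages.** Let $\lambda$ be the continuous function that vanishes outside $[1,13]$, equals $1-\epsilon$ on $[2,12]$, and is affine on $[1,2]$ and on $[12,13]$. Put
$$\nu=1-\lambda,\qquad K_j=1000^{\,n+1-j},\qquad \delta=\frac{\epsilon^2}{4(n+D)}.$$

The *level-$j$ centre* of slot $i$ is $c_i^j=\sum_{l>j}\sigma_l(i)d_l$. Thus $c_i^0=c_i$ and $c_i^n=0$.

For $1\le j\le n$, we build gadgets $s_j$ and $z_j$ that behave as follows at $x=c+\xi$, whenever $c$ is a level-$j$ centre and $|\xi|<2d_j$:
$$s_j(x)\subseteq1-(1+K_j)H(\xi),\qquad z_j(x)\subseteq1-(1+1/K_j)\,Z_{\kappa_j}(2\xi/d_j).$$
Here $\kappa_j=\frac{23}{24}(1+1/K_j)^{-1}$.

To obtain them, start with the expression in $\xi$. For $l=j,\dots,n-1$, apply Lemma 4 to the two intervals $\pm d_{l+1}+(-2d_l,2d_l)$, translating each to $(-2d_l,2d_l)$. The behaviour of $s_j$ and $z_j$ at other inputs will not matter.

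By (1), an output $z$ of $z_j$ satisfies
$$
\begin{aligned}
\xi<d_j/2&\Rightarrow z=1\text{ or }z\in[-\tfrac1{K_j},\tfrac1{24}],&\quad \xi<-d_j/2&\Rightarrow z=1,\\
\xi>-d_j/2&\Rightarrow z=-\tfrac1{K_j}\text{ or }z\in[\tfrac1{24},1],& \xi>d_j/2&\Rightarrow z=-\tfrac1{K_j}.
\end{aligned}\tag{2}
$$

Let $g_j(y)=d_j\big(\lambda(y)-\lambda(-y/K_j)\big)$. Obtain $R_j$ from $R_{j-1}$ by applying three moves, in order, to the points $(x,y)$ of its graph:
$$y\leftarrow y\,s_j(x),\qquad x\leftarrow x+g_j(y),\qquad y\leftarrow y\,z_j(x).$$
The first and third moves use (G2). The second uses (G3) with $A(x,u)=x-u$. In it, $g_j$ is replaced by a gadget from Lemma 5 that has error at most $\delta$ on the whole output range of the gadget being moved.

Each stage uses $R_{j-1}$ once and multiplies $\beta$ by $2^{O(n)}$. So $R_n$ has polynomial size.

Informally, the first move turns the right-hand spikes of each group upside down. The second leans the upright and inverted spikes towards their common centre. The third restores the heights, and it also produces unwanted copies, which we now locate.

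**Step 3: all runs of $R_n$.** A run gives points $(x_j,y_j)$ on the graphs of $R_j$, for $0\le j\le n$. In case (i), every $y_j$ is zero and $|x_n-x_0|\le n\delta$.

In case (ii), write $x_0=c_i+\xi_0$, so that $|\xi_0|\le1/4$. We claim that each $(x_j,y_j)$ is of one of two types.

- *Faithful:* $y_j=y_0$, and $x_j$ is within $j\delta$ of $c_i^j+\xi_0+\nu(y_0)(c_i-c_i^j)$.
- *Stray from stage $l$*, where $1\le l\le j$: $|x_j-c_i^l|\le d_l/2+j\delta$, and
$$y_j\in[-12/K_l,\ 1/2]\ \cup\ (-\infty,\ -K_l/24].$$

The point $(x_0,y_0)$ is faithful. Assume the claim for $j-1$, and put $\sigma=\sigma_j(i)$. For either type, $x_{j-1}=c_i^j+\sigma d_j+r$, where
$$|r|+\delta\le\tfrac14+\sum_{k<j}d_k+(n+1)\delta<d_j/15.$$
So the first move multiplies the height by 1 if $\sigma=-1$, and by $-K_j$ if $\sigma=+1$.

*Suppose the point is faithful.* The second move shifts $x$ by $-\sigma d_j\lambda(y_0)$, up to error $\delta$. This gives the faithful position for stage $j$. The new local coordinate $\xi=x_j-c_i^j$ satisfies
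$$|\xi-\sigma d_j\nu(y_0)|<d_j/15.$$
In particular, $|\xi|<2d_j$ and $\sigma\xi>-d_j/2$. By (2), the third move either restores the height $y_0$, or else $|\xi|\le d_j/2$ and one of the following holds.

- $\sigma=-1$ and $z\in[-1/K_j,1/24]$. The new height $zy_0$ lies in $[-12/K_j,1/2]$.
- $\sigma=+1$ and $z\in[1/24,1]$. Here $\xi\le d_j/2$ implies $\nu(y_0)<1$, so $y_0>1$. The new height $-K_jzy_0$ is at most $-K_j/24$.

In both cases the new point is stray from stage $j$.

*Suppose the point is stray from stage $l<j$,* with height $y$. Recall that $K_l\ge1000K_j$, and that $g_j$ vanishes outside $[1,13]\cup[-13K_j,-K_j]$.

- If $y\in[-12/K_l,1/2]$, then both $y$ and $-K_jy$ lie in $(-K_j,1)$.
- If $y\le-K_l/24$, then $y<-13K_j$ and $-K_jy>13$.

So the second move shifts $x$ by at most $\delta$, which leaves $\sigma\xi>d_j/2$. By (2), the third move restores the height $y$. This proves the claim.

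**Step 4: magnification.** Define $L_b$ by
$$y\in R_n(xu),\qquad u\in\widetilde\nu(y),$$
where the gadget $\widetilde\nu$ approximates $\nu$ within $\delta$ on the output range of $R_n$. For $|x|\le D$ we have $|x_n-x\nu(y)|\le D\delta$. Since $\nu\ge\epsilon$, the total error after division by $\nu(y)$ is at most $(n+D)\delta/\epsilon=\epsilon/4$.

In case (i), $y=0$ and $|x-x_0|\le\epsilon/4$. Since $x_0$ lies in no $J_k$, the run is background.

If the final point is stray from stage $l$, then $\nu(y)=1$ and $|x-c_i^l|\le d_l/2+\epsilon/4$. Every slot position is at distance at least $14d_l/15$ from every level-$l$ centre. So $x$ is at distance more than 6 from every slot position. Also $|y|\le1/2$ or $y\le-1000/24<-40$. This run is background too.

If the final point is faithful, then $y=y_0$ and
$$\Big|\,x-c_i-\frac{\epsilon}{\nu(y)}(t-c_i)\Big|\le\frac\epsilon4.$$
The factor $\epsilon/\nu(y)$ lies in $[\epsilon,1]$, so $p_i<x<q_i$. If $y<6$, then $|t-c_i|\ge31$, so $|x-c_i|>30\epsilon$. If also $y\ge2$, the factor is 1, and $x$ is within $2\epsilon$ of $p_i$ or $q_i$. The run is a loop. ∎

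## 5. Proof of Theorem 1

Apply Lemma 3 to the gadget $L_0+L_1-5$ on the interval $[c_o,D]$. Take any equilibrium. Let $x$ be the input, and let $y$ and $y'$ be the outputs of $L_0$ and $L_1$.

**Case $x=D$.** Lemma 3 gives $y+y'\ge5$. But every $q_i$ is less than $D$, so both runs are background and $y+y'\le1$. This case cannot occur.

**Case $x=c_o$.** Lemma 3 gives $y+y'\le5$. The run of $L_0$ cannot be background, so it is a loop of some slot $i$. Since $x$ is a slot position, $y'\ge-1/2$. Hence $y<6$, which implies $i\ne o$. As $p_i<c_o<q_i$, Lemma 7(b) gives a solution.

**Case $c_o<x<D$.** Now $y+y'=5$. Both outputs are at most 12, so neither is at most $-40$. Both are therefore at least $-1/2$, and so both are less than 6.

One output is at least $5/2$. Its run is a loop of some slot $k$, and $x$ is within $2\epsilon$ of $p_k$ or $q_k$. This point is not $p_o$, because $x>c_o$. So it is the position $c_l$ of a neighbour $l$ of $k$. If $l$ is inactive, Lemma 7(a) gives a solution.

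Suppose $l$ is active. The other run belongs to the owner of $l$ and has $|x-c_l|\le2\epsilon$, so it is not background. It is a loop of some slot $i$. Its output is less than 6, so $|x-c_i|>30\epsilon$ and $i\ne l$.

The integers $p_i$ and $q_i$ differ from $c_l$, since each is either $p_o$ or the position of a slot of the opposite owner. So $p_i<x<q_i$ implies $p_i<c_l<q_i$, and Lemma 7(b) gives a solution.

To recover the solution, round the inputs of the two copies of $R_0$. Test the resulting slots, their neighbours and $o$ against Lemma 7. This takes polynomial time and needs only polynomially many bits of the equilibrium. ∎

## 6. Proof of Theorem 2

Membership in PPAD is known for all polymatrix games; see [DGP09, DFS20]. We prove hardness.

### 6.1 A player who chooses a point

The following problem is PPAD-complete [CD09]. A circuit colours the grid $\{0,\dots,N-1\}^2$ with colours 1, 2 and 3, where $N\ge2$ is a power of two. The points $(0,j)$ have colour 1, the points $(i,0)$ with $i>0$ have colour 2, and the other boundary points have colour 3. The task is to find a unit square whose corners show all three colours.

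Extend the colouring to $\mathbb Z^2$. Outside the grid, use colour 1 if $i\le0$, colour 2 if $i>0\ge j$, and colour 3 otherwise. This creates no new solution.

The root player has three actions, identified with the points
$$v_1=(3N,-2),\qquad v_2=(-2,3N),\qquad v_3=(-2,-2).$$
Its mixed strategy is a point $(s,t)$ of their triangle. Consider the nine *samples* $(s+r/9,\,t+r/9)$, for $r=0,\dots,8$. The colour of a sample is the colour of its integer part. All nine integer parts are corners of the unit square with lower left corner $(\lfloor s\rfloor,\lfloor t\rfloor)$.

A sample is *clean* if both its fractional parts lie in $[0,0.9]$. At least seven samples are clean.

We will produce a *vote* in $[0,1]$ for each sample and each colour. For a clean sample, the vote is 1 if the sample has that colour and 0 otherwise. Let $n_k$ be the total vote for colour $k$. The root's three actions pay $n_1-n_3$, $n_2-n_3$ and 0.

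**Lemma 10.** If the root plays a best response, then the samples show all three colours.

*Proof.* We have $\max_kn_k\ge3$, and unclean samples contribute at most 2 to each $n_k$. So every action in the root's support is the colour of some sample. It suffices to show that the support is full.

If action 1 is unused, then $s=-2$ and only colour 1 occurs, a contradiction.

If action 2 is unused, then $t=-2$, so colour 3 is absent and action 3 is unused. The root is then at $v_1$, where colour 1 is absent, a contradiction.

So colours 1 and 2 both occur. If action 3 is unused, then $s+t=3N-2$, so $s\ge N$ or $t\ge N$. This excludes colour 1 or colour 2, a contradiction. ∎

Put $\gamma_1=(1,0)$, $\gamma_2=(0,1)$ and $\gamma_3=(-1,-1)$. It remains to compute the votes and deliver $\sum_kn_k\gamma_k=(n_1-n_3,\,n_2-n_3)$ to the root.

### 6.2 Computing with two registers

**Lemma 11.** For every Boolean circuit $\varphi$ on pairs of $m$-bit integers, one can construct a polynomial-size sequence of instructions of the forms
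$$\text{if }X\ge\theta\text{ then }Y\leftarrow Y+c,\qquad\text{if }Y\ge\theta\text{ then }X\leftarrow X+c,$$
with integers $\theta,c$, that starts from $(X,Y)=(i,j)$ and ends with $X=1+\varphi(i,j)$.

*Proof.* Suppose we know that $0\le Y<\Lambda$. The two instructions
$$\text{if }X\ge\theta\text{ then }Y\leftarrow Y+\Lambda;\qquad\text{if }Y\ge\Lambda\text{ then }X\leftarrow X+c$$
perform "if $X\ge\theta$ then $X\leftarrow X+c$". They record the outcome in $Y$ and leave $0\le Y<2\Lambda$. There is a symmetric macro with the registers exchanged.

Assume that $\varphi$ has $g$ gates, all NAND. First move the bits of $X$, leading bit first, above the bits of $Y$. To do so, use the macro with $\theta=-c=2^k$ for $k=m-1,\dots,0$, and $\Lambda=2^m,2^{m+1},\dots$ Then move all $2m$ bits of $Y$ to $X$ by the symmetric macro, with $\Lambda=4^{g+1},4^{g+2},\dots$

In base 4, $X$ now consists of the input bits followed by $g+1$ zeros. Assign the zeros to the gates in topological order, and the last zero to the result. Add 1 to every digit.

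Now remove the leading digits one at a time. When a digit is reached, it equals 1 plus the input bit, or 1 plus the number of true inputs of its gate. In either case it determines a truth value.

To remove the digit in place $k$, apply the macro for $d=3,2,1$ in turn, with $\theta=d4^k$ and $c=-d4^k+e_d$. If $d$ means false, then $e_d=0$. If $d$ means true, then $e_d$ adds 1 to the digit at the end of each outgoing wire. The output gate has a wire to the result digit.

No digit exceeds 3, so there are no carries, and exactly one of the three tests succeeds. The last remaining digit is $1+\varphi(i,j)$. ∎

For each colour, take this program for the predicate "$(i-2,j-2)$ has that colour", and run it on each sample translated by $(2,2)$. On clean samples the program works on the real coordinates and preserves their fractional parts. Each test need only return 0 at or below $\theta-0.1$, and 1 at or above $\theta$. The vote is an element of $H(X-1.95)$ at the end of the program.

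### 6.3 Pairs of players

A player with $d+1$ actions chooses a point of a simplex in $\mathbb R^d$: identify the actions with the vertices and take the expectation. A *pair* consists of adjacent players $w,z$ with payoffs
$$\langle w,\,a-z\rangle\qquad\text{and}\qquad\langle z,\,w-b\rangle.$$
Here $a$ is a sum of affine functions of the other neighbours of $w$, and $b$ is such a sum for the other neighbours of $z$. These are polymatrix payoffs. For fixed $a$ and $b$, mutual best responses are exactly the saddle points of $\langle w-b,\,a-z\rangle$.

We use two types of pair, first described on unbounded domains.

- **Linear pair.** Both domains are $\mathbb R^2$. The only saddle point is $z=a$, $w=b$.
- **Rectifying pair.** Both domains are $\mathbb R^2\times[0,\infty)$, and $b_3=1$. The conditions on the third coordinates are $z_3\ge a_3$, with equality if $w_3>0$, and $w_3\le1$, with equality if $z_3>0$. So the saddle points are
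$$z=(a_1,a_2,\max(a_3,0)),\qquad w=(b_1,b_2,\mu),\quad\mu\in H(a_3).$$

Let $E$ be this compact set of saddle points. Replace the two domains by simplices inside them whose product contains a relative neighbourhood of $E$. The new set of saddle points is convex and contains $E$. It has no other points near $E$, because a local optimum of a linear function on a convex domain is global. So it equals $E$.

Thus linear pairs need three actions and rectifying pairs need four.

Below, $a$ depends only on the root, a $z$-player nearer the root, or a leaf. Likewise $b$ depends only on $w$-players farther from the root, or a leaf. We can therefore choose the $z$-simplices from the root outwards and the $w$-simplices inwards, large enough for all possible $a$ and $b$. Their vertices have polynomial bit length.

### 6.4 Trees with three actions

Attach to the root a binary tree of linear pairs. In the first pair, $a$ is the root's point. In the others, $a$ is the parent pair's $z$. Let $b$ be the sum of the children's $w$. The tree copies $(s,t)$ to 27 branches, one for each sample and colour, and sums the vectors they return.

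Each branch starts with a pair that translates $(s,t)$ to the initial register values. It then has one linear pair for each instruction. For "if $X\ge\theta$ then $Y\leftarrow Y+c$", attach two two-action leaves:

- to $z$, a leaf with value $e\in H(z_1-\theta+0.05)$;
- to $w$, a leaf with value $e'\in H(w_2-1/2)$.

Put
$$a=z^{\rm prev}+(0,ce'),\qquad b=(w_1^{\rm next},\,e).$$
In equilibrium $z_1=z_1^{\rm prev}$ and $w_2=e$. On a clean sample, $e$ is therefore the correct outcome of the test, $e'=e$, and the instruction is executed. The other kind of instruction is symmetric.

The last pair of the branch has $a=z^{\rm prev}$ and $b=(e,0)$, where $e\in H(z_1-1.95)$ is a leaf. This vote lies in $[0,1]$ and returns unchanged in the first coordinate of the $w$-players. The first pair of a branch for colour $k$ has $b=w_1^{\rm next}\gamma_k$.

The root's neighbour thus holds $\sum_kn_k\gamma_k$. All degrees are at most three, and Lemma 10 proves part 1.

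### 6.5 Paths with four actions

Attach to the root a path $w,z,w,z,\dots$ of rectifying pairs. The first two coordinates of the $z$-players hold the registers. The third holds the positive part of an affine function of the registers, which the next pair can use.

Two rectifications implement
$$Y\leftarrow Y+10c\big(\max(X-\theta+0.1,\,0)-\max(X-\theta,\,0)\big).$$
On clean samples this executes an instruction. It is also a bijection of all of $\mathbb R^2$, and its inverse is obtained by negating $c$. The other kind of instruction is symmetric.

For each of the 27 combinations of a sample and a colour $k$, append a block that does the following:

1. translate $(s,t)$ to the initial register values;
2. run the program;
3. pass through a *voting pair*, with $a_3=X-1.95$;
4. run the inverse program and undo the translation.

Each block restores $(s,t)$ exactly, whether or not its sample is clean. The coordinate $w_3$ of the voting pair is the required vote.

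In each pair put $(b_1,b_2)=(w_1^{\rm next},w_2^{\rm next})$, adding $w_3^{\rm next}\gamma_k$ when the next pair votes for colour $k$. In the last pair put $(b_1,b_2)=0$. The first two coordinates of the root's neighbour then equal $\sum_kn_k\gamma_k$, and Lemma 10 proves part 2.

### 6.6 Approximate equilibria

Scale the payoffs into $[0,1]$ and take an $\varepsilon$-equilibrium. Call an action *near-optimal* if its payoff is within $\sqrt\varepsilon$ of the best. Every other action has probability at most $\sqrt\varepsilon$.

Consider the conditions that the near-optimal actions are best responses and that all other actions have probability zero. In a polymatrix game these form a linear system, which the given profile satisfies within $\sqrt\varepsilon$.

A rational linear system that is satisfiable within $2^{-p}$, for a sufficiently large polynomial $p$ in its size, is satisfiable exactly. So for some $\varepsilon$ with $\log(1/\varepsilon)$ polynomial in the input size, linear programming converts an $\varepsilon$-equilibrium into an exact one. This proves the last assertion of Theorem 2. ∎
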